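\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\Qb{\overline{\mathbb Q}}
\def\Fix{{\rm Fix}}
\def\Gal{{\rm Gal}}
\def\t{\widetilde}
\def\h{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{On isospectral and mutually semiconjugate rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all pairs of rational functions with the same multiplier spectrum. Apart from Latt\`es maps and three families arising from dihedral and icosahedral symmetry, such functions are linked by elementary transformations.
\end{abstract}

\section{Introduction}

Let $A$ and $B$ be complex rational functions of degree at least two. One calls $B$ {\it semiconjugate} to $A$ if $A\circ X=X\circ B$ for a non-constant rational function $X$. The passage from $U\circ V$ to $V\circ U$ is an {\it elementary transformation}. Functions joined by finitely many such passages are {\it equivalent}, written $A\sim B$; this includes conjugate functions. We denote by $S_n(A)$ the multiset of multipliers of $A^{\circ n}$ at its fixed points, counted with multiplicity, and call $A$ and $B$ {\it isospectral} if $S_n(A)=S_n(B)$ for all $n\geq1$. Latt\`es maps and conjugates of $z^{\pm d}$ and $\pm T_d$ are called {\it special}.

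Equivalent functions are both mutually semiconjugate and isospectral \cite{rec}. Pakovich \cite{mut} proved a converse to the first implication: mutually semiconjugate functions are equivalent, unless both are Latt\`es maps with signature $(2,2,2,2)$. In the same paper he asked whether, away from Latt\`es maps, isospectrality alone forces equivalence. Ji and Xie \cite{jx} conjectured that it does.

McMullen \cite{mc} showed that outside the flexible Latt\`es families the spectrum leaves only finitely many conjugacy classes. Ji and Xie \cite{jx} showed that it determines a {\it generic} function; see \cite{hu2}, \cite{zh2} for versions with small periods. For polynomials, Zhang \cite{zh1} described isospectral pairs up to iteration and isolated exceptions (see also \cite{jxz}). The conjecture itself is listed as open in \cite{zh2}.

In this paper we find all isospectral pairs. The conjecture turns out to be false, but the exceptions can be listed. We say that a rational function $F$ {\it normalizes} a finite group $H$ of M\"obius transformations if $F\circ h=\alpha(h)\circ F$, $h\in H$, for an automorphism $\alpha$ of $H$. In this case $F$ descends, through the quotient map $\theta_H:\C\P^1\to\C\P^1/H\cong\C\P^1$, to a rational function $F/H$ of the same degree. We call $F_1/H$ and $F_2/H$ {\it twins} in the following three situations.

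\begin{itemize}
\item[(I)] $H=\{z,1/z\}$, $F_1=F$, $F_2=-F$. Here $F$ commutes with $-z$ and $1/z$, and $F\sim-F$, $1/F\sim-1/F$, $F'(1)=0$.
\item[(II)] $H$ is a subgroup of order five of an icosahedral group $G$, $F_1=F$, $F_2=\iota\circ F$. Here $\iota\in N_G(H)$ is an involution, and $F$ normalizes $G$ and $H$, inducing on $H$ an automorphism of order four.
\item[(III)] $H$ is a subgroup of order four of an icosahedral group $G$, $F_1=\rho\circ F$, $F_2=\rho^{-1}\circ F$. Here $\rho\in N_G(H)$ has order three, and $F$ commutes with every element of $G$.
\end{itemize}

For a Latt\`es map with signature $(2,2,2,2)$ induced by an affine map $az+b$, let $k_n$ be the number of postcritical points fixed by its $n$th iterate.

\begin{theorem}\label{main}
Rational functions $A$ and $B$ of degree at least two are isospectral if and only if one of the following holds:
\begin{itemize}
\item[\rm(1)] $A\sim B$;
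\item[\rm(2)] $A$ and $B$ are Latt\`es maps with signature $(2,2,2,2)$ having the same $a^2$ and the same $k_n$, $n\geq1$;
\item[\rm(3)] $A\sim A'$ and $B\sim B'$ for some twins $A'$, $B'$.
\end{itemize}
\end{theorem}

Each of the three types contains twins that are neither equivalent nor Latt\`es maps. The simplest such pair is
\begin{equation}\label{seven}
A=z^2\left(\frac{z-7}{7z+1}\right)^5,\qquad B=-\frac1A .
\end{equation}
On the other hand, the conjecture holds for polynomials, and it holds in general after iteration. Moreover, in the theorem of \cite{mut} one of the two semiconjugacies can be replaced by isospectrality.

\begin{corollary}\label{cor}
Let $A$ and $B$ be isospectral rational functions of degree $d\geq2$, not both Latt\`es maps with signature $(2,2,2,2)$. Then $A^{\circ2}\sim B^{\circ2}$ or $A^{\circ3}\sim B^{\circ3}$. Furthermore, $A\sim B$ if $B$ is semiconjugate to $A$, if $A$ is a polynomial, or if $d\leq6$.
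\end{corollary}

By \eqref{seven}, the bound on $d$ is sharp. The main step of the proof produces an algebraic relation between $A$ and $B$ out of their multipliers. By a {\it periodic curve} of $(A,B)$ we mean an irreducible curve in $(\C\P^1)^2$, neither vertical nor horizontal, that is mapped to itself by an iterate of $(x,y)\mapsto(A(x),B(y))$. If such a curve exists, $A$ and $B$ are called {\it intertwined}.

\begin{theorem}\label{inter}
Let $A$ and $B$ be non-special rational functions of degree $d\geq2$, and let $c_n$ be the size of the multiset $S_n(A)\cap S_n(B)$. Then $A$ and $B$ are intertwined if and only if $\limsup c_n/d^n>0$.
\end{theorem}

The text is arranged in the following way. In the second section we give a quantitative equidistribution theorem for Galois orbits. In the third section we use it to show that, statistically, equal multipliers come only from periodic curves. Equidistribution was first combined with Zdunik's results in the study of multipliers by Huguin \cite{hu}. In the fourth section we represent intertwined functions as quotients of a single function. In the fifth section we prove the results stated above, by means of a dynamical form of the Gassmann--Sunada method \cite{su} and a converse to it. The sixth section contains examples.

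\section{Galois orbits of periodic points}

In this section and the next, $A$ and $B$ have degree $d\geq2$ and are defined over a number field $K\subset\C$. Their measures of maximal entropy are $\mu_A$ and $\mu_B$. The letter $C$ denotes constants depending only on $A$, $B$, $K$. We write $\langle u\rangle_p$ for the mean of a function $u$ over the $\Gal(\Qb/K)$-orbit of a point $p$. A curve in $(\C\P^1)^2$, possibly reducible, has {\it degree at most $D$} if its bidegree is at most $(D,D)$.

The following quantitative form of Yuan's theorem \cite{yu} is due to Yap \cite{yap}, in greater generality. We include a proof of the case we need. It uses bases of the kind introduced by Baker \cite{ba} and a Bergman function argument in the spirit of \cite{bb}.

\begin{theorem}\label{qe}
Let $M\geq2$, and let $u$ be a real function on $(\C\P^1)^2$ with $\|u\|_{C^3}\leq M$. Then there is a curve $Z$ of degree at most $M^C$ such that
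$$\Big|\langle u\rangle_p-\int u\,d(\mu_A\otimes\mu_B)\Big|\leq 1/M$$
for every periodic point $p\notin Z$ of $(A,B)$.
\end{theorem}

\begin{proof}
After centering, rescaling and changing the sign of $u$, it suffices to prove the following. If $\|u\|_{C^3}\leq1$, the integral of $u$ vanishes, and $0<\epsilon\leq1/2$, then the set $E$ of periodic points with $\langle u\rangle_p>\epsilon$ lies on a curve of degree at most $\epsilon^{-C}$.

Let $\t A$, $\t B$ be homogeneous lifts over $K$. Take a small $t>0$, to be fixed at the end, and the least $l$ with $d^{-l}\leq t^2$. Using Euclidean norms, put
$$W(X,Y)=d^{-l}\log\|\t A^{\circ l}(X)\|+d^{-l}\log\|\t B^{\circ l}(Y)\|.$$
By the chain rule, the function $W-\log\|X\|-\log\|Y\|$ on $(\C\P^1)^2$ has $C^3$-norm at most $\Lambda=t^{-C}$. Let $m\geq1$ be minimal such that $k=d^m-1$ satisfies $k\geq m\Lambda^2t^{-4}$. Then $k\leq t^{-C}$. Put $N=(k+1)^2$.

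Write $\t A^{\circ j}=(P_j,Q_j)$. The products
$$\prod_{j=0}^{m-1}P_j^{a_j}Q_j^{d-1-a_j},\qquad 0\leq a_j\leq d-1,$$
form a basis of the binary forms of degree $k$. This follows by induction on $m$: since $P_1$ and $Q_1$ are coprime, a relation $\sum f_iP_1^iQ_1^{s-i}=0$ with forms $f_i$ of degree $d-1$ must be trivial. Multiplying this basis by the analogous one for $B$, we get a basis $e_1,\dots,e_N$ of the forms of bidegree $(k,k)$. The functions $d^{-j}\log\|\t A^{\circ j}\|$ converge uniformly at the rate $O(d^{-j})$, and likewise for $B$. Hence
\begin{equation}\label{basis}
\log|e_i|\leq kW+C(m+kt^2)\leq kW+Ckt^2.
\end{equation}

Let $\omega$ be the spherical area of mass one, and $dV=\omega\otimes\omega$. For $0\leq r\leq t$, give the forms of bidegree $(k,k)$ the norm
$$\|s\|_r^2=\int|s|^2e^{-2k(W-ru)}dV.$$
Let $\mathcal D(r)$ be the Gram determinant of the $e_i$, and let
$b_r=\sup_{\|s\|_r=1}|s|^2e^{-2k(W-ru)}$ be the Bergman function. Computing in an orthonormal basis, we have
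$$\int b_r\,dV=N,\qquad(\log\mathcal D)'(r)=2k\int u\,b_r\,dV.$$

Write $d^{-l}(A^{\circ l})^*\omega=\rho_1\omega$ and $d^{-l}(B^{\circ l})^*\omega=\rho_2\omega$. Fix a point, and move it to the origin by rotations of the two spheres. On the bidisc of radius $\delta=t/\Lambda$, Taylor's formula gives
$$2(W-ru)\leq2\,{\rm Re}\,h(z_1,z_2)+\sum_{i=1}^2(\rho_i(0)+Ct)|z_i|^2,$$
with equality at the origin, where $h$ is a holomorphic polynomial. Apply the sub-mean value inequality to $|se^{-kh}|^2$ on this bidisc, with the resulting Gaussian weight. Since $kt\delta^2\geq1/t$, we obtain
$$b_r\leq(1+Ct)\,k^2(\rho_1+Ct)(\rho_2+Ct).$$
In particular, $b_t\leq Ck^3$. Moreover, $b_r/N$ and $\rho_1\rho_2$ are probability densities, so this inequality shows that they are $Ct$-close in $L^1(dV)$. The measures $\rho_1\omega-\mu_A$ and $\rho_2\omega-\mu_B$ have potentials of size $O(d^{-l})$, whence $\int u\rho_1\rho_2\,dV=O(t^2)$. Thus $(\log\mathcal D)'\leq CkNt$. By \eqref{basis} and Hadamard's inequality $\log\mathcal D(0)\leq CkNt^2$, and therefore
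\begin{equation}\label{gram}
\log\mathcal D(t)\leq CkNt^2 .
\end{equation}

Suppose that no non-zero form of bidegree $(k,k)$ vanishes on $E$. Then there are $p_1,\dots,p_N\in E$ with lifts $\t p_j$ such that $\Delta=\det(e_i(\t p_j))\neq0$. After scaling, we may assume that the lifts are periodic under $(\t A,\t B)$. At every place of $K$ the ratio $\|\t A(X)\|/\|X\|^d$ lies between two positive constants, and at almost all places it equals one. So non-zero periodic vectors have a common denominator $q\in\Z$, and their archimedean norms are bounded above and below. Consequently, $q^{2m(d-1)N}\Delta$ is a non-zero algebraic integer whose conjugates over $\Q$ are at most $e^{CmN}$ in modulus. Since its norm is at least one in modulus, the mean of $\log|\tau\Delta|$ over $\tau\in\Gal(\Qb/K)$ is at least $-CmN\geq-CkNt^2$.

On the other hand, $|W(\tau\t p_j)|\leq Ct^2$, and Hadamard's inequality gives
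$$|\tau\Delta|^2\prod_je^{-2k(W-tu)(\tau\t p_j)}\leq\mathcal D(t)\prod_jb_t(\tau p_j).$$
By \eqref{gram}, it follows that $\log|\tau\Delta|+kt\sum_ju(\tau p_j)\leq CkNt^2$. Averaging over $\tau$, we get $\epsilon\leq Ct$. This is false when $t$ is a sufficiently small constant multiple of $\epsilon$, and for this choice $k\leq\epsilon^{-C}$.
\end{proof}

\begin{corollary}\label{qe1}
If $u$ is a real function on $\C\P^1$ with $\|u\|_{C^3}\leq M$, $M\geq2$, then $|\langle u\rangle_x-\int u\,d\mu_A|\leq1/M$ for all but at most $M^C$ periodic points $x$ of $A$.
\end{corollary}

\begin{proof}
Regard $u$ as a function of two variables. Each exceptional $x$ gives a vertical line contained in $Z$.
\end{proof}

\section{Multipliers and periodic curves}

We now assume in addition that $A$ and $B$ are non-special. Let $\Fix_n(A)$ be the set of fixed points of $A^{\circ n}$. A {\it matching of level $n$} is a subset of $\Fix_n(A)\times\Fix_n(B)$ that projects injectively to both factors and consists of pairs $(x,y)$ with $(A^{\circ n})'(x)=(B^{\circ n})'(y)$. The aim of this section is the following statement.

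\begin{theorem}\label{key}
In any sequence of matchings of levels $n\to\infty$, all but $o(d^n)$ pairs lie on periodic curves of $(A,B)$.
\end{theorem}

We use two known results. The first is the theorem of Ghioca, Nguyen and Ye (\cite{gny}, Theorem 1.1): an irreducible curve, neither vertical nor horizontal, that contains infinitely many preperiodic points of $(A,B)$ is preperiodic. If these points are periodic, they lie on the cycle of curves into which the curve falls, and so the curve is itself periodic.

For the second, let $\|A'\|$ be the spherical derivative, and put
$$\chi_A=\int\log\|A'\|\,d\mu_A,\qquad\varphi=\log\|A'\|-\chi_A .$$
The series
$$v_A=\int\varphi^2d\mu_A+2\sum_{j\geq1}\int\varphi\cdot(\varphi\circ A^{\circ j})\,d\mu_A$$
converges to a non-negative number, which vanishes only if $\varphi$ is a coboundary in $L^2(\mu_A)$ \cite{puz}. Zdunik \cite{zd} proved that this happens only for special functions. Thus $v_A>0$ and $v_B>0$.

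We first remove the singularities of $\varphi$. Since $\mu_A$ has H\"older potentials, $\mu_A\{\|A'\|<r\}\leq Cr^\beta$ for some $\beta>0$. Fix a smooth non-decreasing function $\eta$, constant on $(-\infty,-1]$ and equal to the identity on $[0,\infty)$. For a sufficiently large constant $a$ and $k\geq1$, the function
$$\varphi_k=\eta(\log\|A'\|+ak)-ak-\chi_A$$
equals $\varphi$ where $\|A'\|\geq e^{-ak}$, and satisfies
$$|\varphi_k|\leq Ck,\qquad\|\varphi_k\|_{C^3}\leq e^{Ck},\qquad\|\varphi_k-\varphi\|_{L^2(\mu_A)}\leq C2^{-k}.$$
Define $\psi_k$ in the same way for $B$. For $n\geq2$ put $\kappa=\lceil3\log_2n\rceil$ and
$$U_n=\sum_{i=0}^{n-1}\varphi_\kappa\circ A^{\circ i},\qquad V_n=\sum_{i=0}^{n-1}\psi_\kappa\circ B^{\circ i}.$$
Corollary \ref{qe1}, applied to a smooth cutoff function, shows that only $O(d^n/n^3)$ points of $\Fix_n(A)$ satisfy $\|A'\|<e^{-a\kappa}$. Hence
\begin{equation}\label{mult}
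U_n(x)=\log|(A^{\circ n})'(x)|-n\chi_A
\end{equation}
for all but $O(d^n/n^2)$ points $x\in\Fix_n(A)$, and similarly for $V_n$.

Call a positive measure on $\Fix_n(A)$ {\it admissible} if it is invariant under $A$ and $\Gal(\Qb/K)$, and every point has mass at most $d^{-n}$. Call a positive measure on $\Fix_n(A)\times\Fix_n(B)$ {\it admissible} if it is invariant under $A\times{\rm id}$, ${\rm id}\times B$ and $\Gal(\Qb/K)$, and both marginals are admissible. The total mass $|\nu|$ of such a measure is at most two.

\begin{lemma}\label{var}
For admissible measures $\nu_n$ on $\Fix_n(A)$ we have
$$\int U_n^2\,d\nu_n=nv_A|\nu_n|+o(n).$$
\end{lemma}

\begin{proof}
The integral equals $n\sum_{j\in\Z/n}I_j$, where
$I_j=\int\varphi_\kappa\cdot(\varphi_\kappa\circ A^{\circ j})\,d\nu_n=I_{n-j}$.
Apply Theorem \ref{qe} to $(A,A)$ and $u=\varphi_\kappa(x)\varphi_\kappa(y)$. We get a curve $Z$ of degree at most $D=n^C$ outside which $|\langle u\rangle_p|\leq Cn^{-3}$. Put $J=\lfloor\log_dD\rfloor$.

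For $J<j\leq n/2$ the graph of $A^{\circ j}$ is not a component of $Z$, so it meets $Z$ in at most $2Dd^{n/2}$ points. By Galois invariance, $I_j=O(n^{-3})$ for these $j$.

For $0\leq j\leq J$ the integrand of $I_j$ has $C^3$-norm at most $n^C$, and Corollary \ref{qe1} gives
$$I_j=|\nu_n|\int\varphi\cdot(\varphi\circ A^{\circ j})\,d\mu_A+O(n^{-3}).$$
It remains to sum over $j$.
\end{proof}

\begin{lemma}\label{curve}
If $\nu$ is an admissible measure on $\Fix_n(A)\times\Fix_n(B)$, and $Z$ is a curve of degree at most $D$, $D\geq2$, then
$$\nu(Z)\leq C\big(n^{-1}\log D+nD^2d^{-n/2}\big).$$
\end{lemma}

\begin{proof}
Vertical and horizontal lines have mass at most $d^{-n}$, so we may assume that $Z$ contains none. Then on every component of $Z$ the ratio $\deg y/\deg x$ of the degrees of the coordinates lies in $[1/D,D]$. The map $T={\rm id}\times B$ multiplies this ratio by $d$. So for $j>J=\lfloor2\log_dD\rfloor$ the curves $Z$ and $T^{-j}(Z)$ have no common component, and meet in at most $2D^2d^j$ points.

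Remove these points from $Z$ for all $J<j\leq n/2$. The removed mass is at most $nD^2d^{-n/2}$. For any $p\in\Fix_n(A)\times\Fix_n(B)$, the residues $j\in\Z/n$ for which $T^j(p)$ belongs to the remaining set $Z'$ are within distance $J$ of each other. Since $\nu$ is $T$-invariant, $n\,\nu(Z')\leq(2J+1)|\nu|$.
\end{proof}

\begin{lemma}\label{cov}
Let $\nu_n$ be admissible measures on $\Fix_n(A)\times\Fix_n(B)$ that vanish on all periodic curves. Then $\int U_n(x)V_n(y)\,d\nu_n=o(n)$.
\end{lemma}

\begin{proof}
Put $u_k=\varphi_k(x)\psi_k(y)$. By invariance, the integral equals $n^2\int\langle u_\kappa\rangle_p\,d\nu_n(p)$. By Theorem \ref{qe} there are curves $Z_k$ of degree at most $e^{Ck}$, independent of $n$, such that $|\langle u_k\rangle_p|\leq C2^{-k}$ for periodic $p\notin Z_k$.

By Corollary \ref{qe1}, all but $n^C$ periodic points $x$ satisfy
$$\langle\varphi_k^2\rangle_x\leq C,\qquad\langle(\varphi_\kappa-\varphi_k)^2\rangle_x\leq C4^{-k}\qquad(1\leq k\leq\kappa),$$
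and the same is true for $y$ and $\psi_k$. The pairs with an exceptional coordinate have total mass at most $n^Cd^{-n}$. For any other pair $p$, the Cauchy--Schwarz inequality gives $|\langle u_\kappa\rangle_p|\leq C$, and gives $|\langle u_\kappa\rangle_p|\leq C2^{-k}$ whenever $k\leq\kappa$ and $p\notin Z_k$. Considering the least $k$ with $p\in Z_k$, we obtain
$$n\int|\langle u_\kappa\rangle_p|\,d\nu_n\leq o(1)+C\sum_{k=1}^{\kappa}2^{-k}\,n\,\nu_n(Z_k).$$
By Lemma \ref{curve}, $n\,\nu_n(Z_k)\leq Ck$ for all $k\leq\kappa$. For fixed $k$, every component of $Z_k$ is a vertical or horizontal line, or is a periodic curve, or contains only finitely many periodic points. Hence $n\,\nu_n(Z_k)\to0$, and the sum tends to zero by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Give mass $d^{-n}$ to every pair of the matching that lies on no periodic curve. Average this measure over the finite permutation group generated by $A\times{\rm id}$, ${\rm id}\times B$ and $\Gal(\Qb/K)$. This group preserves both the equality of multipliers and the set of pairs lying on periodic curves. So we obtain an admissible measure $\nu_n$ that vanishes on periodic curves and is carried by pairs with equal multipliers. We must show that $|\nu_n|\to0$.

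Since $U_n$ and $V_n$ are $O(n\log n)$, equality \eqref{mult} gives
$$\int(U_n-V_n)^2d\nu_n=n^2(\chi_A-\chi_B)^2|\nu_n|+O(\log^2n).$$
By Lemmas \ref{var} and \ref{cov}, the same integral is $n(v_A+v_B)|\nu_n|+o(n)$. Therefore
$$\big(v_A+v_B-n(\chi_A-\chi_B)^2\big)\,|\nu_n|\to0.$$
For large $n$ the first factor is bounded away from zero, whether or not $\chi_A=\chi_B$.
\end{proof}

\section{Equivalence and intertwining}

Being special is preserved in both directions by semiconjugacy and by iteration (\cite{mil}, Corollary 4.3; \cite{fin}, Section 2). We also need the following consequences of Theorems 1.1 and 1.2 of \cite{fin}.

\begin{theorem}\label{fin}
Let $A$ be non-special of degree $d\geq2$. Then the number of conjugacy classes of functions equivalent to $A$ is bounded in terms of $d$. Moreover, there are finitely many rational functions $X_i$ such that every non-constant rational function commuting with $A$ has the form $X_i\circ A^{\circ j}$. \qed
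\end{theorem}

The rest of this section puts the theory of periodic curves into the form that we need. Lemma \ref{core} is a version of Pakovich's lifting theorem \cite{inv}, and the finiteness of the group $G$ below corresponds to a theorem of Beaumont \cite{be}; compare \cite{per}. The use of difference fields in such questions goes back at least to \cite{ms}. Everything in this section remains valid with $\Qb$ in place of $\C$.

\begin{lemma}\label{bound}
If a non-special function $F$ of degree $d\geq2$ normalizes $H$, then $|H|\leq\max(60,2d)$. If $H$ is cyclic, then $|H|\leq d$.
\end{lemma}

\begin{proof}
If $H$ is cyclic of order $m$, then $F=z^rR(z^m)$ in a suitable coordinate, and $m>d$ would force $F=cz^{\pm d}$. Any finite M\"obius group of order greater than $60$ has a characteristic cyclic subgroup of index at most two.
\end{proof}

Let $\Omega_A=\bigcup_j\C(z_j)$, where $z_0$ is transcendental and $A(z_{j+1})=z_j$. Let $\sigma=\sigma_A$ be the automorphism $z_j\mapsto A(z_j)$ of $\Omega_A$. Field automorphisms fix $\C$ and act on the right, so that their products correspond to compositions of rational functions in the same order. A {\it model} is a subfield $L$, finitely generated over $\C$, with $L^\sigma\subset L$ and $\bigcup_jL^{\sigma^{-j}}=\Omega_A$. By L\"uroth's theorem $L=\C(w)$, and the equality $w^\sigma=A_L(w)$ defines a rational function $A_L$ up to conjugacy.

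\begin{lemma}\label{model}
$A\sim B$ if and only if $(\Omega_A,\sigma_A)\cong(\Omega_B,\sigma_B)$.
\end{lemma}

\begin{proof}
The pairs are isomorphic exactly when $B=A_L$ for some model $L$. The fields $L'$ with $L^\sigma\subset L'\subset L=\C(w)$ are the fields $\C(V(w))$ with $A_L=U\circ V$. They are models, and $A_{L'}=V\circ U$. So it suffices to join any two models by such steps. A compositum of models is a model, so we may assume that one contains the other, say $L\subset L_0$. The composita $L_j=L\cdot L_0^{\sigma^j}$ satisfy $L_j^\sigma\subset L_{j+1}\subset L_j$, and $L_j=L$ for large $j$.
\end{proof}

In particular, $A\sim B$ implies $A^{\circ n}\sim B^{\circ n}$. Call a finite extension of $\Omega_A$, inside a fixed algebraic closure, {\it stable} if some positive power of $\sigma_A$ extends to an automorphism of it.

\begin{lemma}\label{core}
If $A$ is non-special of degree $d\geq2$, then $\Omega_A$ has a largest stable extension $\h\Omega$. It is Galois, $\sigma$ extends to it, and $(\h\Omega,\sigma)\cong(\Omega_{\h A},\sigma_{\h A})$ for a non-special function $\h A$ of degree $d$.
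\end{lemma}

\begin{proof}
Extend $\sigma$ to the algebraic closure. The normal closure of a stable extension is invariant under some $\sigma^k$, and so it lies in a finite Galois extension $\Omega'$ invariant under $\sigma$. Such extensions are closed under composita. It is therefore enough to bound the order of $H=\Gal(\Omega'/\Omega_A)$ and to prove the last assertion for $\Omega'$.

Let $\Omega'=\Omega_A(\xi)$. For large $j$ the field $L=\C(z_j,\xi)$ is $H$-invariant, $L^\sigma\subset L$, and $\bigcup_iL^{\sigma^{-i}}=\Omega'$. The curve of $L$ thus carries an endomorphism $\h A$ semiconjugate to $A$, and hence of degree $d$. So the genus of this curve is at most one, and it is zero because $A$ is not a Latt\`es map. The function $\h A$ is non-special and normalizes $H$, and Lemma \ref{bound} applies.
\end{proof}

Since $\sigma$ normalizes the finite group $\Gal(\h\Omega/\Omega_A)$, we obtain the following property.

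\smallskip
$(\star)$ {\it Let $\sigma'$ be an automorphism of a finite extension $\Omega'$ of $\Omega_A$ that extends $\sigma_A^k$, $k\geq1$. Then $\h\Omega$ is also the largest stable extension of $(\Omega',\sigma')$, and any extension of $\sigma'$ to $\h\Omega$ satisfies $\sigma'^{\,j}=\sigma^{kj}$ for some $j\geq1$.}
\smallskip

If a function $F$ of degree at least two normalizes $G$, the functions $g\circ F^{\circ j}$ embed in the group $\Gamma=G\rtimes\langle F\rangle$, in which we omit the sign $\circ$. Some power of $F$ is central in $\Gamma$, and $\Gamma$ acts on the set of periodic points of $F$. Any two elements of a coset $GF^e$ have the same $N$th power for some $N\geq1$.

\begin{theorem}\label{struct}
Let $A$ be non-special of degree $d\geq2$. Then there are a non-special function $F$, a finite group $G$ normalized by $F$, and $e\geq1$ with the following properties.
\begin{itemize}
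\item[\rm(a)] Every non-special $B$ of degree $d$ intertwined with $A$, including $A$ itself, is equivalent to $F_1/H$ for some subgroup $H\subset G$ and some $F_1\in GF^e$ normalizing $H$.
\item[\rm(b)] If $F_1\in GF^e$ normalizes $H\subset G$, then conjugating $F_1$ and $H$ by an element of $\Gamma$ does not change the equivalence class of $F_1/H$.
\item[\rm(c)] Let $F_i\in GF^e$ normalize $H_i\subset G$, $i=1,2$. If $x$, $y$ are periodic points of $F$ and $(\theta_{H_1}(x),\theta_{H_2}(y))$ lies on a periodic curve of $(F_1/H_1,F_2/H_2)$, then $y\in\Gamma x$.
\end{itemize}
\end{theorem}

\begin{proof}
Define $\Gamma$ as the group of automorphisms of $\h\Omega$ that commute with a positive power of $\sigma$. Let $\C(w)$ be a model of $\h\Omega$ with $w^\sigma=\h A(w)$. Put
$$\deg\gamma=[L:\C(w^\gamma)]/[L:\C(w)],$$
where $L$ is any finitely generated subfield containing $w$ and $w^\gamma$. This number does not depend on $L$, and does not change if $w$ is replaced by another non-constant element. So $\deg$ is a homomorphism. Let $G$ be its kernel.

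If $\gamma$ commutes with $\sigma^k$, then for large $j$ the element $w^{\gamma\sigma^{kj}}$ is a rational function of $w$. This function commutes with $\h A^{\circ k}$ and determines $\gamma\sigma^{kj}$. By Theorem \ref{fin}, $\langle\sigma^k\rangle$ has finite index in its centralizer. Hence the centralizer $G_k$ of $\sigma^k$ in $G$ is finite. It is normalized by $\sigma$ and acts faithfully on the model generated by the $G_k$-orbit of $w$. By Lemma \ref{bound}, $|G_k|\leq\max(60,2d)$. Thus $G=\bigcup_kG_{k!}$ is finite.

Every element of $\Gamma$ has a positive power in $\langle\sigma\rangle$. So $\deg\Gamma$ consists of rational numbers that are rational powers of $d$, and it is cyclic. Choose $\tau$ whose degree generates it and exceeds one. Then $\sigma\in G\tau^e$ and $\tau^a=\sigma^b$ with $e,a,b\geq1$. The field $L=\C(z)$ generated by the elements $w^{\tau^ig}$, $0\leq i<a$, $g\in G$, is mapped into itself by $G$ and $\tau$. This realizes $G$ as a M\"obius group and $\tau$ as a rational function $F$, with $\h\Omega=\Omega_F$ and $\Gamma=G\rtimes\langle F\rangle$.

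If $F_1$ normalizes $H$, then $L^H$ is a model of $(\h\Omega^H,F_1)$ with rational function $F_1/H$. Now (b) follows from Lemma \ref{model}.

Let $Z$ be a periodic curve of $(A,B)$, of period $k$. The direct limit of its function field under the induced endomorphism is a finite extension $\Omega'$ of both $\Omega_A$ and $\Omega_B$. It has an automorphism extending $\sigma_A^k$ and $\sigma_B^k$. By $(\star)$, the fields $\Omega_A$ and $\Omega_B$ have the same largest stable extension, on which $\sigma_A^N=\sigma_B^N$ for some $N\geq1$. Hence $\sigma_B\in GF^e$ and $\Gal(\h\Omega/\Omega_B)\subset G$. This proves (a).

In (c), choose $N$ so that $F_1^N=F_2^N=F^{eN}$ fixes $x$ and $y$, and the period of the given curve divides $N$. The map $(F^{eN},F^{eN})$ acts on the finitely many components of the preimage of the curve that pass through $(x,y)$. So one of them, $Z$, is a periodic curve of $(F,F)$. The field $\Omega_F$ has no proper stable extension. Hence the field $\Omega'$ attached to $Z$ coincides with both copies of $\Omega_F$, and $Z$ has generic point $(z,z^\gamma)$ with $\gamma\in\Gamma$. Therefore $Z$ is parametrized by $(F^i,gF^j)$ for some $g\in G$ and $i,j\geq0$, where we may take $F^i$ central. Then $F^i(y)=gF^j(x)$.
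\end{proof}

\section{Isospectrality and finite groups}

For a rational function $F$ consider the formal sum $s(F)=\sum_{F(x)=x}[F'(x)]$, with the convention $[1]=0$. Multiple fixed points have multiplier one. So functions of the same degree have the same $S_1$ exactly when they have the same $s$.

Let $F$ normalize $H$, and let $H_x$ be the stabilizer of $x$. Over each fixed point of $F/H$ there are exactly $|H|$ pairs $(x,h)$ with $hF(x)=x$, and $\theta_H$ has local degree $|H_x|$ at $x$. Thus
\begin{equation}\label{trace}
|H|\,s(F/H)=\sum_{h\in H}\ \sum_{hF(x)=x}\big[(hF)'(x)^{|H_x|}\big].
\end{equation}

\begin{lemma}\label{twins}
Twins are isospectral. They have the same $r$th iterate, where $r=2$ for types {\rm(I)}, {\rm(II)} and $r=3$ for type {\rm(III)}. Given the other conditions in {\rm(I)}, the condition $F'(1)=0$ is necessary for isospectrality.
\end{lemma}

\begin{proof}
If $r\mid n$, then $HF_1^n=HF_2^n$, so the $n$th iterates coincide. Let $r\nmid n$. We claim that the exponents $|H_x|$ can be dropped from formula \eqref{trace} for $F_i^n$. In type (I), the points with $H_x\neq1$ are $\pm1$, and they are critical. In type (II), we have $F=z^{\pm2}R(z^5)$ in a coordinate where these points are $0$ and $\infty$, so again they are critical. In type (III), $hF_i^n$ permutes the three involutions of $H$ cyclically. If it fixes $x$, it preserves the cyclic group $H_x$, which must then be trivial.

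In type (I) it remains to note that
$$s(F^{\circ n})=s(-F^{\circ n}),\qquad s(1/F^{\circ n})=s(-1/F^{\circ n})$$
for odd $n$, because equivalent functions are isospectral. In types (II) and (III), an element of $GF^n$ is determined by the automorphism it induces on $G$, which is an element of ${\rm Aut}(G)=S_5$. For the elements of $HF_1^n\cup HF_2^n$ these automorphisms are all $4$-cycles in type (II), and all $3$-cycles in type (III). In either case they are conjugate under $A_5$. So the functions themselves are conjugate under $G$.

Finally, drop the condition $F'(1)=0$ in (I). Exchanging $F$ and $-F$ if necessary, we have $F(\pm1)=\pm1$. With $\lambda=F'(1)=F'(-1)$, formula \eqref{trace} gives
$$s(F_1/H)-s(F_2/H)=2[\lambda^2]-[\lambda]-[-\lambda],$$
which vanishes only for $\lambda=0$.
\end{proof}

\begin{lemma}\label{special}
If $A$ is special, then $B$ is isospectral to $A$ if and only if $B$ is conjugate to $A$ or condition {\rm(2)} of Theorem \ref{main} holds.
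\end{lemma}

\begin{proof}
The multipliers of a special function lie in a number field, and by \cite{hu} only special functions have this property. So we may assume that $B$ is special.

The multiset $S_2$ contains zero twice for $z^{\pm d}$, once for $\pm T_d$, and not at all for Latt\`es maps. The functions $z^d$ and $z^{-d}$ are distinguished by whether $0\in S_1$. The functions $T_d$ and $-T_d$ are conjugate for even $d$, and for odd $d$ they are distinguished by whether $d^2\in S_1$.

A Latt\`es map is the quotient of a map $az+b$ of a torus by a rotation group of order $l\in\{2,3,4,6\}$ \cite{mil}, and \eqref{trace} applies to this quotient. It shows that for large $n$ the elements of $S_n$ of modulus $|a|^n=d^{n/2}$ take exactly the $l$ values $\zeta a^n$, $\zeta^l=1$. So the spectrum determines $l$ and $a^l$. For $l\geq3$ the conjugacy class is determined by $l$, $a^l$, and whether $a^l\in S_1$ (\cite{mil}, Theorem 5.2). For $l=2$, formula \eqref{trace} reads
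$$2s(A^{\circ n})=\big(|1-a^n|^2-k_n\big)[a^n]+\big(|1+a^n|^2-k_n\big)[-a^n]+2k_n[a^{2n}].$$
Thus the spectrum carries the same information as $a^2$ and the numbers $k_n$.
\end{proof}

The next theorem is the converse to the Gassmann--Sunada construction.

\begin{theorem}\label{alg}
Let $A$ and $B$ be isospectral non-special functions of degree $d$, defined over $\Qb$. Then either $A\sim B$, or $d\geq7$ and condition {\rm(3)} of Theorem \ref{main} holds.
\end{theorem}

\begin{proof}
A rational function has finitely many parabolic points, and the multiplicity of a multiple fixed point does not change under iteration. So there are matchings of level $n$ with $d^n+O(1)$ pairs, and by Theorem \ref{key} the functions $A$ and $B$ are intertwined. Their periodic curves contain infinitely many periodic points, and hence are defined over $\Qb$. By Theorem \ref{struct} over $\Qb$, we may assume that $A=F_1/H_1$ and $B=F_2/H_2$.

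We claim that for every conjugacy class $\mathcal C$ of $\Gamma$
\begin{equation}\label{gass}
|\mathcal C\cap H_1F_1^n|=|\mathcal C\cap H_2F_2^n|,\qquad n\geq0.
\end{equation}
Discard the finitely many points with non-trivial stabilizer in $G$. If $\theta_{H_i}(x)$ is fixed by $(F_i/H_i)^{\circ n}$, then $x$ is periodic for $F$ and is fixed by a unique element of $GF^{en}$. This element lies in $H_iF_i^n$, and its conjugacy class depends only on the orbit $\Gamma x$. Each element of $GF^{en}$ has $d^n+O(1)$ distinct fixed points. So the number of fixed points of $(F_i/H_i)^{\circ n}$ of class $\mathcal C$ is
$$d^n\,|\mathcal C\cap H_iF_i^n|/|H_i|+O(1).$$
By Theorems \ref{key} and \ref{struct}(c), in all but $o(d^n)$ pairs of a matching the two points have the same class. Hence the two fractions $|\mathcal C\cap H_iF_i^n|/|H_i|$ differ by $o(1)$, and so they are equal for large $n$. Multiplying by a central element $F_1^N=F_2^N$, we see that they are equal for all $n\geq0$. The case $n=0$, $\mathcal C=\{1\}$ gives $|H_1|=|H_2|$, and \eqref{gass} follows.

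By Theorem \ref{struct}(b), we may conjugate the pair $(H_2,F_2)$ in $\Gamma$. If $H_1$ is normal in $\Gamma$, then \eqref{gass} shows that $H_2=H_1$ and that $F_2$ is conjugate to an element of $H_1F_1$. Thus $A\sim B$. This covers cyclic $G$. From now on $H_1$ is not normal, and there are three cases.

\smallskip
{\it Case 1: $G$ is dihedral and has a cyclic subgroup $R$ of index two that is normal in $\Gamma$.} All subgroups of $R$ are normal in $\Gamma$. By \eqref{gass}, $H_1\cap R=H_2\cap R$. Dividing $\Gamma$ and the sphere by this subgroup preserves \eqref{gass} and property (b), so we may assume that it is trivial. Then the groups $H_i$ have order two, and after a conjugation $H_1=H_2=H=\{1,h\}$, where $h\notin R$.

The element $F_2F_1^{-1}\in G$ commutes with $h$. If it lies in $H$, then $A=B$. Otherwise $m=|R|$ is even, and we may assume that $F_2=\iota F_1$, where $\iota$ is the involution of $R$. It is central in $\Gamma$. Choose the coordinate so that $h=1/z$ and $\iota=-z$. The group $\Gamma/R$ is abelian, and $h\notin R$. So \eqref{gass} with $n=1$ says that $F_1$ is conjugate in $\Gamma$ to $\iota F_1$, and $hF_1$ to $\iota hF_1$. By (b), $F_1\sim-F_1$ and $1/F_1\sim-1/F_1$. By Lemma \ref{twins}, $F_1'(1)=0$. We have obtained twins of type (I).

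Suppose that $m\leq6$. Then ${\rm Aut}(R)$ is generated by inversion. Replacing $F$ by $hF$ if necessary, we may assume that $F$ commutes with $R$. One of $F_1$, $hF_1$ lies in $RF^e$. This element commutes with $R$, $F$ and $h$, so it is central, and cannot be conjugate to its product with $\iota$. Thus $m\geq8$, and $d\geq8$ by Lemma \ref{bound}.

\smallskip
{\it Case 2: $G$ is dihedral and has no such subgroup.} Then $G$ is the four-group, and $F$ permutes its involutions cyclically. Again we may assume that $H_1=H_2=H$ has order two. Since $F_1$ normalizes $H$, we have $3\mid e$, and so $F^e$ is central. The set $GF^e$ consists of two cosets of $H$, and exactly one of them contains $F^e$. By \eqref{gass}, $HF_1=HF_2$, so $A=B$.

\smallskip
{\it Case 3: $G$ is $A_4$, $S_4$ or $A_5$.} Conjugation gives a homomorphism $\pi$ from $\Gamma$ to $\Sigma={\rm Aut}(G)$, which is $S_4$, $S_4$ or $S_5$ respectively. It is injective on every coset of $G$. In each of the three groups $G$, a subgroup is determined up to conjugacy by its order and the cycle types of its elements. So we may assume that $H_1=H_2=H$.

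The cosets $H\pi(F_1)$ and $H\pi(F_2)$ are elements of $Q=N_\Sigma(H)/H$. By \eqref{gass}, they contain the same number of permutations of each cycle type. If they coincide, then $A=B$. Otherwise neither of them is $H$, and so $|Q|\geq3$. For non-normal $H$, this leaves the following possibilities.
\begin{itemize}
\item $H=\langle(12)(34)\rangle$ and $|Q|=4$. The three non-trivial cosets consist of transpositions, of double transpositions, and of $4$-cycles. So this case does not occur.
\item $G=A_5$, $H=\langle(123)\rangle$ and $|Q|=4$. The three non-trivial cosets contain three, one and no transpositions. So this case does not occur either.
\item $G=A_5$, $|H|=5$ and $Q=\Z/4$. Our cosets must be the two that consist of $4$-cycles, and we obtain twins of type (II).
\item $G=A_5$, $|H|=4$ and $Q=S_3$. If our cosets are odd, they are conjugate under $N_G(H)$, and $A\sim B$. If they are even, they are $H\rho$ and $H\rho^{-1}$, where $\rho=\pi(F_1)\in G$ has order three. Then $\rho^{-1}F_1$ commutes with $G$, and we obtain twins of type (III).
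\end{itemize}
For $G=A_5$ the critical set of $F_1$ is $G$-invariant, and so it has at least $12$ points. Thus $d\geq7$.
\end{proof}

To pass from $\Qb$ to $\C$, fix $d$. The following conditions define constructible sets over $\Qb$ in the space of coefficients.
\begin{itemize}
\item Being special. This means being a self-covering of an orbifold with one of the six Euclidean signatures.
\item Equivalence of non-special functions. By Theorem \ref{fin}, chains of bounded length suffice.
\item Condition (3) of Theorem \ref{main} for non-special functions. This follows from the previous item.
\item Intertwining of non-special functions. By Theorem \ref{struct} and Lemma \ref{bound}, it implies that $A\sim F_1/H_1$ and $B\sim F_2/H_2$, where $F_1$ normalizes a group $G\supset H_1,H_2$ of bounded order and $F_2\in GF_1$. Conversely, these relations imply intertwining, since $F_1$ and $F_2$ have a common iterate.
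\end{itemize}
Furthermore, each inequality $c_n\geq{\rm const}$ defines a Zariski closed set over $\Q$, and hence so does any family of such inequalities. In particular, isospectrality is a closed condition. Finally, a non-empty constructible set over $\Qb$ has a $\Qb$-point.

\begin{proof}[Proof of Theorem \ref{main}]
Sufficiency follows from \cite{rec} and Lemmas \ref{twins} and \ref{special}. If $A$ or $B$ is special, necessity follows from Lemma \ref{special}. The non-special isospectral pairs of degree $d$ that violate the conclusion of Theorem \ref{alg} form a constructible set over $\Qb$ without $\Qb$-points. So this set is empty, and Theorem \ref{alg} holds over $\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inter}]
Suppose that $\limsup c_n/d^n>0$, but $A$ and $B$ are not intertwined. By the above, there is a non-special non-intertwined pair over $\Qb$ with at least $c_n$ common multipliers at each level $n$. This contradicts Theorem \ref{key}.

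Conversely, let $A$ and $B$ be intertwined. We may assume that they are $F_1/H_1$ and $F_2/H_2$. For infinitely many $n$ we have $F_1^n=F_2^n$. Take a maximal set of fixed points of this function that have trivial stabilizers in $G$ and lie in distinct $G$-orbits. Their images under $(\theta_{H_1},\theta_{H_2})$ form a matching, so $c_n\geq d^n/|G|-O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{special}, we may assume that $A$ and $B$ are non-special. The statements about iterates and about $d\leq6$ follow from Theorem \ref{alg} over $\C$ and Lemma \ref{twins}.

A semiconjugacy from $B$ to $A$ makes $(\Omega_B,\sigma_B)$ a finite extension of $(\Omega_A,\sigma_A)$. By $(\star)$, the two fields have the same $\h\Omega$. The degree $[\h\Omega:\Omega_A]$ depends only on the isomorphism class of $(\Omega_A,\sigma_A^6)$. Since $A^{\circ6}\sim B^{\circ6}$, it equals $[\h\Omega:\Omega_B]$. Hence $\Omega_A=\Omega_B$, and $A\sim B$ by Lemma \ref{model}.

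Finally, suppose that a polynomial $A$ is equivalent to a twin $F_i/H$. Then $F_i$ is semiconjugate to $A$, and the preimage of $\infty$ is a finite completely invariant set of $F_i$. As $F_i$ is non-special, it has exactly one exceptional point. But in all three types an iterate of $F_i$ commutes with a non-cyclic finite M\"obius group. This group would fix the exceptional point, which is impossible.
\end{proof}

\section{Examples of non-equivalent twins}

The functions below have prime degree, so for them equivalence is the same as conjugacy. They have periodic critical points, and hence are not Latt\`es maps.

\smallskip
{\it Type} (I). Let
$$F=z^3\,\frac{5z^8+11}{11z^8+5},\qquad\frac{zF'}{F}=\frac{165(z^8-1)^2}{(5z^8+11)(11z^8+5)}.$$
Then $F$ commutes with $-z$ and $1/z$, and $F'(1)=0$. For $\zeta=e^{\pi i/4}$ we have $F(\zeta z)=\zeta^3F(z)$. Hence $\zeta^2z$ conjugates $F$ to $-F$, and $\zeta z$ conjugates $1/F$ to $-1/F$. So the function $A$ defined by $A(z+1/z)=F+1/F$ and the function $-A$ are twins of degree $11$. The underlying group is the affine group of $\Z/8$, a classical source of Gassmann triples.

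All critical points of $F$ have local degree three. So the points where $\pm A$ has local degree two are the preimages of $\{2,-2\}$ outside this set. The points $2$ and $-2$ are fixed by $A$ and interchanged by $-A$. Thus $A\not\sim-A$.

\smallskip
{\it Type} (II). Klein's icosahedral group $G$ is generated by $\zeta z$, where now $\zeta=e^{2\pi i/5}$, and $T=(c-z)/(1+cz)$, where $c=(\sqrt5-1)/2$. It contains $\iota=-1/z$. For
$$F=z^2\,\frac{z^5-7}{7z^5+1}$$
direct substitution gives $F(\zeta z)=\zeta^2F(z)$ and $F\circ T=\iota\circ T\circ F$. So $F$ induces a non-trivial endomorphism of the simple group $G$, which is necessarily an automorphism. With $H=\langle\zeta z\rangle$ and $\theta_H=z^5$ we obtain the twins \eqref{seven}. For both functions the points of local degree five are $7$ and $-1/7$, and their images are $0$ and $\infty$. These images are fixed by $A$ and interchanged by $B$. Thus $A\not\sim B$.

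\smallskip
{\it Type} (III). There is a function $F$ of degree $11$ commuting with $G$ \cite{dm}. It permutes each of the $G$-orbits of sizes $12$, $20$ and $30$. Its critical divisor is $G$-invariant of degree $20$, and so it is the orbit of size $20$. It follows that each of the twins $\rho^{\pm1}F/H$ has five critical points over each of the three branch values of $\theta_H$, and permutes its remaining five critical points.

A conjugacy between the twins must therefore preserve the set of these three branch values. So it lifts to a M\"obius transformation $g$ normalizing $H$, with $g\rho Fg^{-1}\in H\rho^{-1}F$. Then $g$ preserves the critical set of $F$. Since $G$ is a maximal finite M\"obius group, $g\in G$, and hence $g\rho g^{-1}\in H\rho^{-1}$. This is impossible, because $N_G(H)/H$ is cyclic of order three. Thus these twins are not equivalent either.

\end{document}
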